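\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A.1}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\eps{\epsilon}
\def\jx{\langle x\rangle}
\def\m{\mathfrak m}
\def\Lb{\underline L}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\cR{\mathcal R}

\begin{document}

\title[Absence of singular spectrum under Kato's condition]
{Absence of singular spectrum for multidimensional Schr\"odinger operators
under Kato's decay condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=-\Delta+V$ in $\R^d$, $d\ge2$, where $V$ is bounded and measurable and
$K=\limsup_{|x|\to\infty}|x||V(x)|$ is finite. We prove that the spectrum of $H$
above $(2K/\pi)^2$ is purely absolutely continuous and has infinite multiplicity.
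The constant is optimal in every dimension. In particular, a potential of size
$o(1/|x|)$ produces no singular spectrum at positive energies. For such potentials
we construct, at almost every positive energy, infinitely many independent solutions
whose squared $L^2$ norms over balls grow at most linearly with the radius. We also
find the exact speed of propagation of wave packets. The main tool is a monotonicity
formula for the wave equation, which yields a Sommerfeld radiation condition after
averaging over the energy.
\end{abstract}

\maketitle

\section{Introduction and main results}

How fast must a potential decay for the Schr\"odinger operator to keep the spectral
type of the Laplacian, if nothing is known about the potential except its size?
We study this question for
\[ H=-\Delta+V(x)\quad\text{in }L^2(\R^d),\qquad d\ge2, \]
where $V$ is real, measurable and bounded. Our only further hypothesis is the one
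introduced by Kato \cite{Ka} in his work on positive eigenvalues:
\begin{equation}\label{K}
K=\limsup_{|x|\to\infty}|x|\,|V(x)|<\infty .
\end{equation}
We put $E_*=(2K/\pi)^2$, $r=|x|$ and $\jx=(1+r^2)^{1/2}$. The norms in $L^2(\R^d)$
and in the Sobolev space $W^1_2(\R^d)$ are written $\|\cdot\|$ and $\|\cdot\|_1$, and
$\|\cdot\|_{B_R}$ is the $L^2$ norm over $B_R=\{r<R\}$. The absolutely continuous part
of $H$ is multiplication by $E$ in a direct integral $\int^\oplus\mathcal H_E\,dE$,
and $\dim\mathcal H_E$ is its multiplicity at $E$. Our main result is the following.

\begin{theorem}\label{main}
Under the assumption \eqref{K}, the operator $H$ has neither eigenvalues nor singular
continuous spectrum in $(E_*,\infty)$. Its absolutely continuous spectrum has infinite
multiplicity at almost every $E>E_*$. In particular, if $V(x)=o(1/|x|)$, these
conclusions hold on all of $(0,\infty)$.
\end{theorem}

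\noindent{\it Remarks.} 1. The number $E_*$ cannot be lowered. In every dimension,
each $E\in(0,E_*)$ is an eigenvalue for some potential satisfying \eqref{K}; see
Section 6.

\smallskip
2. Singular continuous spectrum remains absent above $E_*$ if a long range potential
with a decaying radial derivative is added to $V$; see the Appendix.
\medskip

Kato \cite{Ka} proved in 1959 that \eqref{K} excludes eigenvalues above $K^2$. The
continuous spectrum has been understood under a stronger hypothesis. The theory of
Agmon \cite{Ag} and Agmon and H\"ormander \cite{AH,Ho} requires $|V(x)|\le h(|x|)$ with
$h$ decreasing and integrable, and so it misses even $h(r)=1/(r\log r)$. For
$V=o(1/|x|)$ the commutator estimate of Mourre \cite{Mou} holds, but the additional
regularity that his method needs in order to exclude singular continuous spectrum is
not available; see Gol\'enia and Mandich \cite{GM}. There is a real obstruction here.
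Both methods bound the resolvent locally uniformly in the energy, and such bounds are
false for potentials of size $o(1/|x|)$ (Section 6).

In one dimension, the eigenvalue bound $E_*$ is due to Atkinson and Everitt \cite{AE},
and Remling \cite{Re} proved that the spectrum above $E_*$ is purely absolutely
continuous. Kiselev \cite{Ki} later excluded singular continuous spectrum below $E_*$
as well. Moreover, absolutely continuous spectrum fills the positive half-line as soon
as $|V(x)|\le C\jx^{-\gamma}$ with $\gamma>1/2$ \cite{CK,Re,DK}.

Kiselev and Last \cite{KL} asked for the borderline rate of decay in higher dimensions.
Their Conjecture I asserts that $\gamma>1/2$ is again enough for absolutely continuous
spectrum to fill the half-line. Simon \cite{Si} proposed a weighted $L^2$ version, which
Becker and Yang \cite{BY} have recently disproved. The known positive results use more
than the size of $V$. They assume oscillation \cite{De1,LNS}, bounds on derivatives
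\cite{Pe}, randomness \cite{Bo}, or a typical coupling constant \cite{Sa}; see the survey
\cite{De2}. As far as we know, Theorem \ref{main} is the first result in dimension
$d\ge2$ that gives absolutely continuous spectrum, or excludes singular continuous
spectrum, for all potentials below a nonintegrable decreasing envelope. The replacement
of Kato's bound $K^2$ by the optimal one also seems to be new for $d\ge2$. We claim
nothing for $\gamma<1$.

Conjecture II of \cite{KL} is a stronger statement about solutions. It asks, for almost
every $E>0$, for a nonzero solution of $(H-E)u=0$ with
$\liminf R^{-1}\|u\|_{B_R}^2<\infty$. Our second result proves this, and more, for
potentials of size $o(1/|x|)$.

\begin{theorem}\label{sol}
Let $V(x)=o(1/|x|)$. For almost every $E>0$, the solutions of $(H-E)u=0$ that satisfy
\begin{equation}\label{lin}
\sup_{R\ge1}R^{-1}\|u\|_{B_R}^2<\infty
\end{equation}
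form an infinite dimensional space. Moreover, if $f\in L^2$ has compact support, then
for almost every $E>0$ the limit $\lim_{\eta\downarrow0}(H-E-i\eta)^{-1}f$ exists in
$L^2_{\rm loc}$ and satisfies \eqref{lin}.
\end{theorem}

The third result says that wave packets travel at exactly the free speed, up to an
error with a power saving.

\begin{theorem}\label{dyn}
Assume \eqref{K}. Let $\jx f\in L^2$, and let the spectral measure of $f$ have compact
support in $(E_*,\infty)$. Then there are $\beta>0$ and $C$ such that
\[ \big\|\big(|x|-2t\sqrt H\big)e^{-itH}f\big\|\le Ct^{1-\beta},\qquad t\ge1. \]
In particular, $t^{-2}\big\||x|e^{-itH}f\big\|^2\to4(Hf,f)$.
\end{theorem}

All three theorems come from an averaged form of the Sommerfeld radiation condition.
Let
\[ T=\nabla\jx\cdot\nabla+\tfrac12\Delta\jx=-\tfrac12[H,\jx]. \]
This is a skew-symmetric version of the radial derivative $\partial_r$.

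\begin{theorem}\label{rad}
Assume \eqref{K}, and let $I\subset(E_*,\infty)$ be a compact interval. There are
$\beta\in(0,1/2)$ and $C$ such that, whenever $\|f\|=1$, $\|\jx f\|\le R$ and
$0<\eta\le1$,
\[ \eta\int_I\big\|(T-i\sqrt z\,)(H-z)^{-1}f\big\|^2\,dE\le C(R\eta)^{2\beta},
\qquad z=E+i\eta . \]
\end{theorem}

To exploit the average over $E$ we pass to the wave equation $u_{tt}+Hu=0$. We find a
functional of the solution that penalizes both incoming motion and lagging behind the
light cone $r=t$. Its weight on the outgoing part of the wave vanishes at the cone, and
its weight on the incoming part blows up there. In the time derivative of the functional
these two effects balance, and they absorb a potential of size $1/r$ without
differentiating it. The technique descends from the multipliers of Morawetz \cite{Mor}.
Weights adapted to the light cone are familiar from the work of Alinhac \cite{Al},
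Lindblad and Sterbenz \cite{LS}, and Dafermos and Rodnianski \cite{DR}. Deep inside the
cone we use a propagation observable in the manner of Sigal and Soffer \cite{SS} and
Graf \cite{Gr}. The constant $2/\pi$ comes from a sharp inequality of Bernstein type.

Section 2 contains this inequality, the resulting commutator estimate, and the absence
of eigenvalues. Section 3 treats the wave equation. Theorems \ref{rad}, \ref{main} and
\ref{sol} are proved in Section 4, and Theorem \ref{dyn} in Section 5. Examples appear
in Section 6, and long range potentials in the Appendix.

\section{Solutions and spectrum: Eigenvalues}

We start with an inequality on the line, for which we do not know a reference.

\begin{lemma}\label{bern}
If the Fourier transform of $\psi\in L^2(\R)$ is supported in $[-k,k]$, then
\[ \int|\Re(\bar\psi\psi')|\le\frac{2k}{\pi}\int|\psi|^2 . \]
\end{lemma}

\begin{proof}
By scaling and by taking real and imaginary parts, we may assume that $k=1$ and that
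$\psi$ is real and nonzero. Then $\psi$ is analytic, and all its derivatives are in $L^2$
and vanish at infinity. Put $g=\psi+\psi''$ and $S=\|\psi\|^2-\|\psi'\|^2$. By
Plancherel's theorem, $\|g'\|^2\le\|g\|^2\le S$. Write
$\psi'+i\psi=\varrho e^{i\varphi}$. For a $2\pi$-periodic $C^1$ function $F$ and
$p=1,2$, the function $\varrho^pF(\varphi)$ is locally Lipschitz. Away from the isolated
zeros of $\varrho$,
\begin{equation}\label{pr}
\big(\varrho^pF(\varphi)\big)'=\varrho^pF'(\varphi)
+g\varrho^{p-1}\big(pF(\varphi)\cos\varphi-F'(\varphi)\sin\varphi\big).
\end{equation}

Let $c_n=1/(\pi n(4n^2-1))$, so that $\sum_{n\ge1}c_n\le1/(2\pi)$, and define
\begin{align*}
h(\varphi)&=-\sum_{n\ge1}c_n\sin4n\varphi,\\
\Phi(\varphi)&=\sum_{n\ge1}c_n\Big(\frac{2n+1}{4n-1}\cos(4n-1)\varphi
-\frac{2n-1}{4n+1}\cos(4n+1)\varphi\Big).
\end{align*}
Then $h'=|\sin2\varphi|-2/\pi$ and $\Phi'=2h\cos\varphi-h'\sin\varphi$. Since
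$h(0)=\Phi(\pi/2)=0$, on $[0,\pi/2]$ we have $h=\sin^2\varphi-2\varphi/\pi$ and
$\Phi=2-\frac2\pi(3\cos\varphi+2\varphi\sin\varphi)$. By symmetry it follows that for
all $\varphi$
\begin{equation}\label{Phi}
\Phi\cos\varphi-\Phi'\sin\varphi=2|\cos\varphi|-\frac2\pi(1+2\cos^2\varphi)
\le\frac\pi4-\frac2\pi .
\end{equation}
Integrate \eqref{pr} with $p=2$ and $F=h$, using
$\varrho^2|\sin2\varphi|=2|\psi\psi'|$ and $\int\varrho^2=2\|\psi\|^2-S$. Then apply
\eqref{pr} with $p=1$ and $F=\Phi$, and integrate by parts. This gives
\begin{align}
2\int|\psi\psi'|-\frac4\pi\|\psi\|^2&=-\frac2\pi S-\int g\varrho\,\Phi'\notag\\
&=-\frac2\pi S+\int g^2(\Phi\cos\varphi-\Phi'\sin\varphi)+\int g'\varrho\,\Phi .
\label{bid}
\end{align}
For $j\ge3$, the function $Z=\varrho e^{ij\varphi}$ satisfies $|Z'-ijZ|\le j|g|$ by
\eqref{pr}. Since the Fourier transform of $g'$ is supported in $[-1,1]$, we get
$|\int g'Z|\le\frac j{j-1}\|g'\|\|g\|\le\frac j{j-1}S$. Hence
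\[ \Big|\int g'\varrho\,\Phi\Big|\le S\sum_{n\ge1}c_n
\Big(\frac{2n+1}{4n-2}+\frac{2n-1}{4n}\Big)\le\frac S\pi . \]
Together with \eqref{Phi}, this bounds \eqref{bid} by $(\pi/4-3/\pi)S\le0$.
\end{proof}

Fix once and for all a smooth radial function $\zeta$ with $0\le\zeta\le1$, equal to $1$
on $B_1$ and supported in $B_2$. Let $D=x\cdot\nabla+d/2$, and consider the commutator
form
\[ \m(w)=\|\nabla w\|^2+\Re\int V\bar w\,Dw\,dx . \]
It is bounded on $W^1_2$, because $rV$ is bounded. For real $E$ we have the virial
identity
\begin{equation}\label{vir}
\m(w)=\Re\int\overline{(H-E)w}\;Dw\,dx
\quad\text{if }w\in W^2_2\text{ and }\jx(H-E)w\in L^2 .
\end{equation}
For compactly supported $w$ this is an integration by parts. The general case follows by
applying it to $\zeta(x/n)w$ and letting $n\to\infty$.

\begin{lemma}\label{seq}
Let $E=k^2$, $k>0$. Suppose that $w_n$ is bounded in $W^2_2$, that $w_n\to0$ in
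$L^2_{\rm loc}$, and that $\|(H-E)w_n\|\to0$. Then
\[ \|\nabla w_n\|^2=E\|w_n\|^2+o(1),\qquad
\m(w_n)\ge\Big(1-\frac{2K}{\pi k}\Big)\|\nabla w_n\|^2-o(1). \]
\end{lemma}

\begin{proof}
Since $\|Vw_n\|\to0$, we have $\|(\Delta+E)w_n\|\to0$, which gives the first claim. For
the second it suffices to show that
\begin{equation}\label{goal}
\int r|V|\,|\Re(\bar w_n\partial_rw_n)|\,dx\le\frac{2kK}\pi\|w_n\|^2+o(1).
\end{equation}
Fix $k'>k$. If $w\in W_2^2$ and $w^\flat$ is its Fourier projection onto
$\{|\xi|\le k'\}$, then $\|w-w^\flat\|_1\le C_{k'}\|(\Delta+E)w\|$. Applying Lemma
\ref{bern} to $w^\flat$ on the lines parallel to a unit vector $\nu$, we obtain
\begin{equation}\label{dir}
\int|\Re(\bar w\,\partial_\nu w)|\,dx\le\frac{2k'}\pi\|w\|^2
+C_{k'}\|w\|_1\|(\Delta+E)w\|.
\end{equation}
For large $\ell$, take a smooth partition of unity $\sum_j\chi_j^2=1$, where
$\chi_j(x)=\chi(x/\ell-j)$, $j\in\mathbb Z^d$, and $\chi$ has compact support. Put
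$w_{nj}=\chi_jw_n$. Then
$\Re(\bar w_n\partial_rw_n)=\sum_j\Re(\bar w_{nj}\partial_rw_{nj})$, and
\[ \sum_j\|w_{nj}\|_1^2\le C,\qquad
\sum_j\|(\Delta+E)w_{nj}\|^2\le C\ell^{-2}+o(1). \]
The finitely many $\chi_j$ whose supports meet $B_{\ell^2}$ contribute $o(1)$ to
\eqref{goal}. On the support of any other $\chi_j$, the vector $x/r$ is within $C/\ell$
of a fixed unit vector. So by \eqref{dir} the left side of \eqref{goal} is at most
\[ \Big(\sup_{r\ge\ell^2}r|V|\Big)\Big(\frac{2k'}\pi\|w_n\|^2+\frac{C_{k'}}\ell\Big)+o(1). \]
Now let $\ell\to\infty$ and then $k'\to k$.
\end{proof}

We shall apply \eqref{vir} to weighted functions $w=\phi u$, where $\phi>0$ is smooth and
radial. With $a=\nabla\log\phi$,
\begin{equation}\label{conj}
(H-E)w=\phi(H-E)u-2a\cdot\nabla w-(\operatorname{div}a-|a|^2)w .
\end{equation}
If $|a|^2+|\operatorname{div}a|\le C(R+r)^{-2}$ for some $R\ge1$, then \eqref{vir} becomes
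\begin{equation}\label{wvir}
\m(w)=\Re\int\overline{\phi(H-E)u}\;Dw-2\int\frac{r\phi'}\phi|\partial_rw|^2
+O\Big(\int\frac{|w|^2+|\nabla w|^2}{R+r}\Big).
\end{equation}

\begin{theorem}\label{noev}
The operator $H$ has no eigenvalues in $(E_*,\infty)$.
\end{theorem}

\begin{proof}
We use the method of Froese and Herbst \cite{FH}. Let $Hu=Eu$ with $u\in W_2^2$ and
$E>E_*$. For $s>0$ put $\phi_n=\jx^s\langle x/n\rangle^{-s}$. These weights are bounded
and nondecreasing in $r$, and they satisfy the condition preceding \eqref{wvir} with
$R=1$, uniformly in $n$. By \eqref{conj}, $\|\phi_nu\|_{W_2^2}\le C\|\phi_nu\|$.

Suppose that $\|\phi_nu\|\to\infty$. Then $w_n=\phi_nu/\|\phi_nu\|$ is bounded in $W^2_2$
and tends to zero locally in $W^1_2$. By \eqref{conj}, $\|(H-E)w_n\|\to0$, and by
\eqref{wvir}, $\m(w_n)\le o(1)$. This contradicts Lemma \ref{seq}. Hence
$\jx^su\in W^1_2$ for every $s$.

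By \cite[Theorem 14.7.2]{Ho}, if $E>0$ and $|V(x)|\le C/|x|$, then a solution of
$(-\Delta+V-E)u=0$ with $\jx^su\in L^2$ and $\jx^s\nabla u\in L^2$ for all $s$ is
identically zero. Thus $u=0$.
\end{proof}

\begin{corollary}\label{mourre}
Let $I\subset(E_*,\infty)$ be compact and let $0\le\kappa<1-2K/(\pi\sqrt{\min I})$. There
are $c_0,C_0>0$ such that for all $E\in I$ and $w\in W^2_2$
\[ \m(w)\ge\kappa\|\nabla w\|^2+c_0\|w\|_1^2-C_0\|(H-E)w\|^2 . \]
\end{corollary}

\begin{proof}
Otherwise there are $E_n\to E\in I$ and $w_n$ with $\|w_n\|_1=1$ and
\[ \m(w_n)<\kappa\|\nabla w_n\|^2+1/n-n\|(H-E_n)w_n\|^2. \]
Then $\|(H-E)w_n\|\to0$, and $w_n$ is bounded in $W^2_2$. By Theorem \ref{noev} its only
weak limit point is zero, so $w_n\to0$ in $L^2_{\rm loc}$. Lemma \ref{seq} now gives a
contradiction.
\end{proof}

The last lemma of this section is needed only for Theorem \ref{sol}.

\begin{lemma}\label{res}
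Let $K=0$, let $I\subset(0,\infty)$ be compact, and let $0<\gamma<1/2$. For all
sufficiently large $R$, all $E\in I$ and $0<\eta\le1/R$,
\[ \|(H-E-i\eta)^{-1}g\|_{B_R}\le C\eta^{-1}(R\eta)^\gamma\|g\|. \]
\end{lemma}

\begin{proof}
Let $u=\zeta(\eta x)(H-E-i\eta)^{-1}g$, so that $\|(H-E)u\|\le C\|g\|$. Let
$\phi=(R^2+r^2)^{-\gamma/2}$ and $w=\phi u$. Then
$M=\|\jx\phi(H-E)u\|\le C\eta^{\gamma-1}\|g\|$. By \eqref{conj} and \eqref{wvir},
\[ \|(H-E)w\|\le M+\frac CR\|w\|_1,\qquad
\m(w)\le CM\|w\|_1+2\gamma\|\nabla w\|^2+\frac CR\|w\|_1^2 . \]
Corollary \ref{mourre} with $\kappa=2\gamma$ gives $\|w\|_1\le CM$ for large $R$.
Finally, $\|u\|_{B_R}\le CR^\gamma\|w\|$.
\end{proof}

\section{Solutions and dynamics: The wave equation}

Let $\omega=\sqrt{\max(H,0)}$. The following estimate is the heart of the paper.

\begin{theorem}\label{wave}
Let $\chi\in C_0^\infty((2K/\pi,\infty))$. There are $\beta\in(0,1/2)$ and $C$ such that,
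if $\|f\|=1$ and $\|\jx f\|\le R$, then $u(t)=e^{-it\omega}\chi(\omega)f$ satisfies
\[ \|(\partial_t+T)u(t)\|\le C(R/t)^\beta,\qquad t>0 . \]
\end{theorem}

By a partition of unity, it suffices to fix $k>2K/\pi$ and to treat $\chi$ supported in
$[k-\delta,k+\delta]$. Here $\delta<k/2$ is a small number that depends only on $k$ and
$V$. The function $u$ solves $u_{tt}+Hu=0$, and $u$ and its time derivatives are bounded
in $W_2^2$ uniformly in $t$ and $f$. We may therefore assume that $t\ge R\ge1$.

In this section, the constants $c,C>0$ may depend on $\chi$. They never depend on $f$,
$R$, $t$, or the parameter $\eps$ introduced below. Write $\nabla_\perp$ for the part of
the gradient orthogonal to $x$, and put
\[ L=\partial_t+\partial_r,\qquad\Lb=\partial_t-\partial_r,\]
\[ e=|u_t|^2+|\nabla u|^2=\tfrac12|Lu|^2+\tfrac12|\Lb u|^2+|\nabla_\perp u|^2 . \]
Thus $Lu$ measures the incoming part of the wave and $\Lb u$ the outgoing part.
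Conservation of energy reads
\begin{equation}\label{en}
\partial_t(e+V|u|^2)=2\operatorname{div}\Re(\bar u_t\nabla u).
\end{equation}

\begin{lemma}\label{prel}
There is $C_1\ge1$, depending only on $k$, such that for every bounded Lipschitz function
$b$ on $\R^d$
\begin{gather}
\|bu\|\le C_1\|bu_t\|+C\|\nabla b\|_\infty,\qquad
\|bu_t\|\le C_1\|bu\|+C\|\nabla b\|_\infty,\label{b1}\\
\|b(u-ik^{-1}u_t)\|+\|b(H-k^2)u\|\le C_1\delta\|bu_t\|+C\|\nabla b\|_\infty .\label{b2}
\end{gather}
Moreover, for $0<\eps<1$ and $t\ge R$,
\begin{equation}\label{ext}
\int_{r\ge(1+\eps)t}e\,dx\le C\eps^{-1}(R/t)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The commutator $[H,b]$ maps $W^1_2$ to $W_2^{-1}$ with norm at most
$2\|\nabla b\|_\infty$. By the Helffer--Sj\"ostrand formula, for $g\in C_0^\infty(\R)$
\begin{equation}\label{hs}
\|[b,g(H)]w\|_1\le C_g\|\nabla b\|_\infty\|w\| .
\end{equation}
A smooth function $G(s)$ on $[k-\delta,k+\delta]$ equals $g(s^2)$ for some such $g$ with
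$\max|g|\le2\max|G|$. So for $w=u$ and $w=u_t$ we have
\[ \|bG(\omega)w\|\le2\max|G|\,\|bw\|+C\|\nabla b\|_\infty. \]
Since $u_t=-i\omega u$, this gives \eqref{b1} and \eqref{b2}.

Taking $b=\min(r,n)$ in \eqref{hs} and letting $n\to\infty$, we see that
$\int re\,dx\le CR$ at time zero. For $0\le s\le t$ let $b_s=\min\{(r-s)_+,t\}$. Then
$\partial_sb_s=-|\nabla b_s|$. As $2|u_t||\nabla u|\le e$, identity \eqref{en} gives
\[ \frac d{ds}\int b_s(e+V|u|^2)\,dx\le\int_{r>s}|V||u|^2\,dx\le\frac C{1+s}. \]
Also $b_s|V|\le r|V|\le C$. Hence at time $t$ we have
$\int b_te\,dx\le C(R+\log(1+t))\le C\sqrt{Rt}$, which implies \eqref{ext}.
\end{proof}

We now introduce the weights. For $0\le y<1$ let
\[ q=\frac{y}{(1-y^2)^{3/4}},\qquad Q=yq,\qquad P=Q+2(1-y^2)^{1/4}. \]
Differentiation gives
\[ Q'=q\,\frac{2-y^2/2}{1-y^2},\qquad P'=q\,\frac{1+y^2/2}{1-y^2}\ge0, \]
and therefore
\begin{equation}\label{PQ}
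\begin{gathered}
Q'-P'=q,\qquad(1+y)(Q'+P')=\frac{3q}{1-y},\\
2q-Q'+yP'=qy\,\frac{1-y/2}{1+y}\ge\frac{qy}4 .
\end{gathered}
\end{equation}
Morally $y=r/t$, but the singularity has to be moved slightly outside the light cone.
For $0<\eps\le1/16$ put
\[ \sigma=1+4\eps,\qquad y=\frac r{\sigma t},\qquad
\Omega=\Omega_t=\{x:2\eps\le y\le1-2\eps\}. \]
Let $\vartheta(y)$ be a smooth function with values in $[0,1]$, equal to $1$ on
$[2\eps,1-2\eps]$, supported in $[\eps,1-\eps]$, and such that $|\vartheta'|\le C/\eps$.
Set $Q_\eps=\vartheta Q$ and $P_\eps=2+\vartheta(P-2)$. With
$\tilde\partial=\partial_r+(d-1)/(2r)$, define
\[ \cE_1(t)=\int\Big(P_\eps(y)(e+V|u|^2)
+Q_\eps(y)\big(2\Re(\bar u_t\tilde\partial u)-V|u|^2\big)\Big)dx . \]
Its rate of decrease will be $\cD_1=X^2+Y^2+Z^2$, where $X,Y,Z\ge0$ and
\[ X^2=\int_\Omega q(1-y)|\Lb u|^2,\qquad Y^2=\int_\Omega\frac q{1-y}|Lu|^2,\qquad
Z^2=\int_\Omega qy|\nabla_\perp u|^2 . \]
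All errors will be bounded by a multiple of
\[ \cR=\eps^{1/4}+\eps^{-N}(R/t)^{1/4}, \]
where $N$ is a sufficiently large absolute constant. Note that $y\ge1-2\eps$ implies
$r\ge(1+\eps)t$, so that \eqref{ext} applies in this region.

\begin{lemma}\label{cone}
If $\delta$ is small enough, then $t\cE_1'\le-c\cD_1+C\cR$.
\end{lemma}

\begin{proof}
The substitution $w\mapsto r^{(d-1)/2}w$ turns $\tilde\partial$ into $\partial_r$, and
turns $-\Delta$ into $-\partial_r^2+r^{-2}(c_d-\Delta_{S^{d-1}})$ with
$c_d=(d-1)(d-3)/4$. Hence, for $b=b(r)\in C_0^\infty((0,\infty))$ and $w\in W^2_2$,
\begin{align*}
2\Re\int b\,\bar w\,\tilde\partial w&=-\int b'|w|^2,\\
-2\Re\int b\,\Delta\bar w\,\tilde\partial w&=\int b'|\tilde\partial w|^2
+\int\Big(\frac{2b}r-b'\Big)\Big(|\nabla_\perp w|^2+\frac{c_d}{r^2}|w|^2\Big).
\end{align*}
We use these identities with $b=Q_\eps(y)$, the first for $w=u_t$ and the second for
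$w=u$. On the supports of $Q_\eps$ and $P_\eps'$ we have $|V|+1/r\le C/(\eps t)$. Put
$v=r/t=\sigma y$ and $p=2\Re(\bar u_t\partial_ru)$. From \eqref{en} and $u_{tt}=-Hu$ we
obtain, up to errors $O(\eps^{-N}/t)$,
\begin{align*}
-\sigma t\frac d{dt}\int P_\eps(e+V|u|^2)&=\int P_\eps'(p+ve),\\
-\sigma t\frac d{dt}\int2Q_\eps\Re(\bar u_t\tilde\partial u)
&=\int Q_\eps'\big(e-2|\nabla_\perp u|^2+vp\big)\\
&\qquad+\int\frac{2Q_\eps}y\big(|\nabla_\perp u|^2+rV\Re(\bar u\,\partial_ru)\big),\\
\sigma t\frac d{dt}\int Q_\eps V|u|^2&=\int\frac{2Q_\eps}y\,rV\Re(\bar uu_t).
\end{align*}
Since $p=\frac12(|Lu|^2-|\Lb u|^2)$, the sum of these three identities is
\begin{equation}\label{id}
\begin{split}
-\sigma t\cE_1'=\int\Big(&\frac{1-v}2(Q_\eps'-P_\eps')|\Lb u|^2
+\frac{1+v}2(Q_\eps'+P_\eps')|Lu|^2\\
&+\Big(\frac{2Q_\eps}y-Q_\eps'+vP_\eps'\Big)|\nabla_\perp u|^2\\
&+\frac{2Q_\eps}y\,rV\Re(\bar u\,Lu)\Big)dx+O(\eps^{-N}/t).
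\end{split}
\end{equation}

For $y\le2\eps$ all the coefficients in \eqref{id} are $O(\eps)$. For $y\ge1-2\eps$ they
are $O(\eps^{-2})$, and we have \eqref{ext}. So the complement of $\Omega$ contributes
$O(\cR)$. On $\Omega$ we use \eqref{PQ}, the inequalities $y\le v\le y+4\eps$, and the
bound $\eps q\le\eps^{1/4}$. They show that the first three terms contribute at least
\[ \tfrac12X^2+\tfrac32Y^2+\tfrac14Z^2-C\eps^{1/4}. \]

It remains to estimate the term with the potential. Since $K<\pi k/2$, we have
$r|V|\le\pi k/2+C/r$, and the summand $C/r$ contributes $O(\cR)$. Let
$\tilde u=u-ik^{-1}u_t$. As $2u_t=Lu+\Lb u$ and $\Re(\overline{iLu}\,Lu)=0$,
\[ 2|\Re(\bar u\,Lu)|\le k^{-1}|\Lb u||Lu|+2|\tilde u||Lu| . \]
So the integral over $\Omega$ of the last term in \eqref{id} is at most
\[ \tfrac\pi2XY+\pi k\|b\tilde u\|\,Y+C\cR,\qquad b=\vartheta\sqrt{q(1-y)}, \]
in absolute value. Outside $\Omega$ we have $b^2\le C\eps^{1/4}$, so that
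$\|bu_t\|^2\le\frac12(X^2+Y^2)+C\eps^{1/4}$. By \eqref{b2} and the trivial bound
$Y\le C/\eps$, it follows that $\|b\tilde u\|Y\le C_1\delta\cD_1+C\cR$. Altogether,
\[ -\sigma t\cE_1'\ge\tfrac12X^2+\tfrac32Y^2-\tfrac\pi2XY+\tfrac14Z^2
-\pi kC_1\delta\cD_1-C\cR . \]
The quadratic form $\frac12X^2+\frac32Y^2-\frac\pi2XY$ is positive definite, because
$\pi/2<\sqrt3$. The lemma follows.
\end{proof}

The quantity $\cD_1$ gives no control near $y=0$. There we use Corollary \ref{mourre}.
For a small $\rho\in(0,1/4]$ put $b_0=\zeta(x/(\rho t))$, $w=b_0u$, and
\[ \cE_0(t)=\frac1t\Re\int\bar w_t\,Dw\,dx,\qquad\cD_0(t)=\int b_0^2\,e\,dx . \]

\begin{lemma}\label{inner}
If $\delta$ and $\rho$ are small enough and $\eps\le\rho/4$, then
\[ |\cE_0|\le\rho\cD_0+C/t,\qquad t\cE_0'\le-c\cD_0+C\cD_1+C/t . \]
\end{lemma}

\begin{proof}
The first inequality holds because $r\le2\rho t$ on the support of $b_0$. Since $D$ is
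skew-symmetric, \eqref{vir} gives
\[ t\cE_0'=-\cE_0-\m(w)+\Re\int\overline{(\partial_t^2+H)w}\;Dw\,dx . \]
The function $(\partial_t^2+H)w$ is supported in the shell
$\Sigma=\{\rho t\le r\le2\rho t\}$, and it is bounded by $Ct^{-1}e^{1/2}+Ct^{-2}|u|$.
Also $|Dw|\le Cte^{1/2}+C|u|$. So the last integral is at most $C\int_\Sigma e\,dx+C/t$.
On $\Sigma$ we have $\rho/2\le y\le1/2$. Hence $\Sigma\subset\Omega$ and
$\int_\Sigma e\,dx\le C\cD_1$.

Next, \eqref{b1} and \eqref{b2} give
\[ \|w\|_1^2\ge C_1^{-2}\cD_0-C/t,\qquad\|(H-k^2)w\|^2\le C_1^2\delta^2\cD_0+C/t . \]
By Corollary \ref{mourre} with $I=\{k^2\}$ and $\kappa=0$,
\[ t\cE_0'\le-\big(c_0C_1^{-2}-C_0C_1^2\delta^2-\rho\big)\cD_0+C\cD_1+C/t . \]
The constants $c_0$, $C_0$ and $C_1$ do not depend on $\delta$ or $\rho$, so the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wave}]
Fix $\delta$ and $\rho$ as in the last two lemmas, with $C_1^2\delta\le k^2$, and let
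$\eps\le\rho/4$. Put
\[ \cN(t)=\int\Big((P_\eps-Q_\eps)e+Q_\eps\big(|Lu|^2+|\nabla_\perp u|^2\big)\Big)dx . \]
We have $P_\eps\ge2$ and $\eps^{1/4}\le P_\eps-Q_\eps\le2$ everywhere, and
$P_\eps-Q_\eps\ge1$ for $r\le t/2$. Therefore
\begin{equation}\label{Nlow}
\|Lu\|^2\le\cN,\qquad\cD_0\le\int_{r\le t/2}e\,dx\le\cN .
\end{equation}
In the other direction,
\begin{equation}\label{Nup}
\cN\le C(\cD_0+\cD_1+\cR).
\end{equation}
Indeed, the region $r\le\rho t$ is controlled by $\cD_0$, and the region $y\ge1-2\eps$ by
\eqref{ext}. The rest lies in $\Omega\cap\{y\ge\rho/2\}$, where $P-Q\le Cq(1-y)$ and
$Q=qy$.

Next we compare $\cE_1$ with $\cN$. Let $b=(P_\eps-Q_\eps)^{1/2}$. Since
$e+p=|Lu|^2+|\nabla_\perp u|^2$,
\[ \cE_1=\int b^2(e+V|u|^2)+\int Q_\eps\big(|Lu|^2+|\nabla_\perp u|^2\big)+O(\cR). \]
Integrating by parts and using \eqref{b1} and \eqref{b2}, we find
\[ \int b^2(|\nabla u|^2+V|u|^2)=\Re\int b^2\bar u\,Hu+O(\cR)
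\ge(k^2-C_1^2\delta)\|bu\|^2-C\cR\ge-C\cR . \]
Thus $\|bu_t\|^2\le\int b^2(e+V|u|^2)+C\cR$. By \eqref{b1} we also have
$\int b^2|V||u|^2\le C\|bu_t\|^2+C\cR$. These two bounds give
\[ c\cN-C\cR\le\cE_1\le C\cN+C\cR . \]

Now let $\cE=\cE_1+\alpha\cE_0$, where $\alpha>0$ is small and independent of $\eps$. By
Lemmas \ref{cone} and \ref{inner} together with \eqref{Nlow} and \eqref{Nup},
\[ c\cN-C\cR\le\cE\le C\cN+C\cR,\qquad t\cE'\le-c\cN+C\cR . \]
Hence $t\cE'\le-a\cE+C\cR$ for some $a\in(0,1/4)$ independent of $\eps$. Since
$\cE(R)\le C\eps^{-N}$, integration from $R$ to $t$ yields
\[ \|Lu(t)\|^2+\int_{r\le t/2}e\,dx\le2\cN(t)\le C\eps^{1/4}+C\eps^{-N}(R/t)^a . \]
The left side does not depend on $\eps$. The choice
$\eps=\frac\rho4(R/t)^{a/(N+1)}$ bounds it by $C(R/t)^{2\beta}$ with $\beta=a/(8N+8)$.
By \eqref{b1} with $b=\zeta(4x/t)$, we also get $\|u(t)\|_{B_{t/4}}\le C(R/t)^\beta$.
The theorem follows, because $|(T-\partial_r)u|\le C\jx^{-1}(|u|+|\nabla u|)$.
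\end{proof}

\section{Solutions and spectrum: Continuous spectrum}

For $\Im z>0$ we write
\[ \theta_f(z)=(H-z)^{-1}f,\qquad Y_f(z)=(T-i\sqrt z\,)\theta_f(z). \]

\begin{proof}[Proof of Theorem \ref{rad}]
Only small $\eta$ need to be considered. Let $J\subset(2K/\pi,\infty)$ be a compact
interval whose interior contains $\{\sqrt E:E\in I\}$. Let $u$ be as in Theorem
\ref{wave}, with $\chi=1$ near $J$. For $\lambda=k+is$, with $k\in J$ and small $s>0$,
the spectral theorem gives
\[ \theta_f(\lambda^2)=\frac i{2\lambda}\int_0^\infty e^{i\lambda t}u(t)\,dt
-\frac{(\omega+\lambda)^{-1}\chi(\omega)f}{2\lambda}
+(H-\lambda^2)^{-1}(1-\chi(\omega))f . \]
The last two terms are uniformly bounded in $W^1_2$. Moreover,
\[ (T-i\lambda)\int_0^\infty e^{i\lambda t}u\,dt
=u(0)+\int_0^\infty e^{i\lambda t}(\partial_t+T)u\,dt . \]
By Plancherel's theorem and Theorem \ref{wave},
\[ \int_J\|Y_f((k+is)^2)\|^2dk\le C+C\int_0^\infty e^{-2st}(R/t)^{2\beta}dt
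\le Cs^{-1}(Rs)^{2\beta}. \]
The function $\|Y_f(\lambda^2)\|^2$ is subharmonic in $\lambda$. Apply the mean value
inequality on discs of radius $c\eta$ centered at $\sqrt{E+i\eta}$, and integrate over
$E\in I$. This gives
\[ \int_I\|Y_f(E+i\eta)\|^2dE\le\frac C\eta\int_{c\eta}^{C\eta}\!\int_J
\|Y_f((k+is)^2)\|^2\,dk\,ds\le C\eta^{-1}(R\eta)^{2\beta}. \qedhere\]
\end{proof}

The radiation condition controls the derivative of the Borel transform. For real $f$ and
$g$ let $F_{fg}(z)=\int g\,\theta_f(z)\,dx$.

\begin{lemma}\label{borel}
Let $I$ and $\beta$ be as in Theorem \ref{rad}. Let $f,g$ be real unit vectors with
$\|\jx f\|\le R$ and $\|\jx g\|\le R$. Then $F_{fg}(\cdot+i\eta)$ converges in $L^1(I)$ as
$\eta\downarrow0$, and
\[ \int_I|F_{fg}(E+i0)-F_{fg}(E+i\eta)|\,dE\le C(R\eta)^\beta,\qquad0<\eta\le1 . \]
\end{lemma}

\begin{proof}
Since $H$ is real, $F_{fg}'(z)=\int\theta_f\theta_g\,dx$, with no complex conjugation.
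Since $T$ is real and skew-symmetric, $\int(\theta_gT\theta_f+\theta_fT\theta_g)\,dx=0$.
Therefore
\[ -2i\sqrt z\,F_{fg}'(z)=\int(\theta_gY_f+\theta_fY_g)\,dx . \]
By the spectral theorem, $\int_\R\|\theta_f(E+i\eta)\|^2dE=\pi/\eta$, and the same holds
for $g$. Theorem \ref{rad} and the Cauchy--Schwarz inequality now give
\[ \int_I|F_{fg}'(E+i\eta)|\,dE\le C\eta^{-1}(R\eta)^\beta. \]
It remains to integrate in $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The measures $\pi^{-1}\Im F_{ff}(E+i\eta)\,dE$ converge weakly to the spectral measure of
$f$. By Lemma \ref{borel}, this measure is absolutely continuous on $(E_*,\infty)$ for
every real $f$ with compact support. Such $f$ span a dense subspace, so $H$ has no
singular spectrum in $(E_*,\infty)$.

To find the multiplicity we use the dependence on $R$ in Lemma \ref{borel}. Suppose that
for some integer $m\ge1$ we have $\dim\mathcal H_E\le m$ on a set $S\subset(E_*,\infty)$
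of positive measure. The case $\mathcal H_E=\{0\}$ is included. Let $E_0=k^2$ be a density
point of $S$ in $(E_*,\infty)$, and let $I$ contain $E_0$ in its interior.

Take real orthonormal spherical harmonics $\mathcal Y_1,\dots,\mathcal Y_n$ and a real
nonzero $\phi\in C_0^\infty((1/4,1/2))$. For large $R$, the functions
\[ f_j(x)=c_R\,r^{-(d-1)/2}\phi(r/R)\cos(kr)\,\mathcal Y_j(x/r) \]
are orthonormal with a suitable normalizing constant $c_R$, and $\|\jx f_j\|\le R$. In
polar coordinates one finds $\|(H-E_0)f_j\|\le C/R+C_n/R^2$. So there is a constant $A$,
independent of $n$, such that for large $R$ the spectral measure of each $f_j$ gives
weight at least $3/4$ to $I_R=[E_0-A/R,E_0+A/R]$.

Let $M_{ij}(E)=\pi^{-1}\Im F_{f_if_j}(E+i0)$. For almost every $E\in I$, this is the Gram
matrix of the components $\xi_j\in\mathcal H_E$ of the vectors $f_j$. Let
$G=\sum_j|\xi_j|^{-1}\xi_j\xi_j^*$, where zero vectors are omitted. For $E\in S$ we have
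$(\operatorname{tr}G)^2\le m\operatorname{tr}G^2$, and therefore
\begin{equation}\label{rank}
\Big(\sum_j\sqrt{M_{jj}}\Big)^2\le m\sum_{i,j}|M_{ij}| .
\end{equation}
We estimate the integrals of both sides over $I_R\cap S$.

Lemma \ref{borel} with $\eta=\tau/R$, $0<\tau\le1$, shows that for measurable $U\subset I$
\[ \int_UM_{jj}\,dE\le C\tau^\beta+|U|R/\tau . \]
Hence there is $a>0$, independent of $n$ and $R$, such that $|U|\le a/R$ implies
$\int_UM_{jj}\,dE\le1/4$. This applies to $U=\{E\in I:M_{jj}>R/a\}$, and for large $R$ it
applies to $U=I_R\setminus S$. Consequently
$\int_{I_R\cap S}\sqrt{M_{jj}}\,dE\ge\frac14\sqrt{a/R}$. By the Cauchy--Schwarz
inequality, the integral of the left side of \eqref{rank} is at least $an^2/(32A)$.

On the other hand, Bessel's inequality gives
$\sum_j|F_{f_if_j}(E+i\eta)|\le\sqrt n/\eta$. Using Lemma \ref{borel} once more on the
right side of \eqref{rank}, we arrive at
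\[ \frac{an^2}{32A}\le m\Big(Cn^2\tau^\beta+\frac{2An^{3/2}}\tau\Big). \]
This is false if we first take $\tau$ small and then $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sol}]
Fix a compact interval $I\subset(0,\infty)$ and a real $f\in L^2$ with compact support.
Constants may now depend on $f$. We remove the outgoing phase from $\theta_f$ by setting
$a(z)=e^{-i\sqrt z\jx}\theta_f(z)$. Then
\[ a'(z)=e^{-i\sqrt z\jx}h,\qquad h=\theta_f'(z)-\frac i{2\sqrt z}\jx\theta_f(z). \]
Since $[H,\jx]=-2T$, the function $h$ belongs to $W_2^2$ and
\[ (H-z)h=\frac i{\sqrt z}\Big(Y_f(z)-\frac12\jx f\Big). \]
Take $\beta$ from Theorem \ref{rad}, and apply Lemma \ref{res} with $\gamma=(1-\beta)/2$.
For $\eta\le1/R$, the factors $e^{\pm i\sqrt z\jx}$ are uniformly bounded on $B_R$. So for
large $R$
\[ \int_I\int_0^{1/R}\|a'(E+i\eta)\|_{B_R}\,d\eta\,dE
\le C\int_0^{1/R}(R\eta)^\gamma\eta^{\beta-3/2}\,d\eta\le CR^{1/2-\beta}. \]
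Divide by $R^{1/2}$ and sum over large $R=2^n$. We find that for almost every $E\in I$
\[ \int_0^{1/R}\|a'(E+i\eta)\|_{B_R}\,d\eta=O(R^{1/2}),\qquad R=2^n\to\infty . \]
For such $E$ the limit $\theta_f(E+i0)$ exists in $L^2_{\rm loc}$, and
\[ \|\theta_f(E+i0)\|_{B_R}\le C\|\theta_f(E+i/R)\|+O(R^{1/2}). \]
Moreover, $\|\theta_f(E+i/R)\|^2=R\Im F_{ff}(E+i/R)$, which is $O(R)$ for almost every
$E$. Thus $\theta_f(E+i0)$ satisfies \eqref{lin}. Complex $f$ are covered by linearity.

Now let $f_1,f_2,\dots$ be real, compactly supported and with dense span. For almost
every $E>0$, the functions $u_j=\Im\theta_{f_j}(E+i0)$ solve $(H-E)u_j=0$ and satisfy
\eqref{lin}. The matrix $\pi^{-1}\int f_iu_j\,dx$ is the Gram matrix of the components of
the $f_j$ in $\mathcal H_E$, and these components have dense span for almost every $E$.
By Theorem \ref{main} the matrix has infinite rank. Hence the $u_j$ span an infinite
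dimensional space.
\end{proof}

\section{Solutions and dynamics: The Schr\"odinger equation}

\begin{proof}[Proof of Theorem \ref{dyn}]
Let $I\subset(E_*,\infty)$ be a compact interval whose interior contains the support of
the spectral measure of $f$. Let $z=E+i\eta$ with $0<\eta\le1$. For $E\in I$ we use
\[ (T-i\omega)\theta_f(z)=Y_f(z)-i(\omega+\sqrt z\,)^{-1}f, \]
where the last term is bounded. For $E\notin I$ the norm of the left side is at most
$C/(1+|E|)$. By Plancherel's theorem and Theorem \ref{rad},
\[ \int_0^\infty e^{-2\eta s}\|(T-i\omega)e^{-isH}f\|^2ds
=\frac1{2\pi}\int_\R\|(T-i\omega)\theta_f(z)\|^2dE\le C\eta^{2\beta-1}. \]
Taking $\eta=1/t$, we get $\int_0^t\|(T-i\omega)e^{-isH}f\|\,ds\le Ct^{1-\beta}$. Since
$i[H,\jx]=2\omega-2i(T-i\omega)$,
\[ e^{itH}(\jx-2t\omega)e^{-itH}f=\jx f-2i\int_0^te^{isH}(T-i\omega)e^{-isH}f\,ds . \]
This proves the theorem, because $0\le\jx-|x|\le1$.
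\end{proof}

\section{Examples and discussion}

We first check that $E_*$ is optimal. The construction is the one-dimensional one
\cite{AE,Re}, applied to the radial equation. Let $0<k<2K/\pi$. Choose a smooth
$\pi$-periodic function $s$ with $\max|s|=1$ such that the mean value $\mu$ of
$s(\varphi)\sin2\varphi$ exceeds $k/K$. For $r\le1$ let $V=0$, and let $u$ be a nonzero
real regular radial solution of $-\Delta u=k^2u$. Write
\[ r^{(d-1)/2}u=\varrho\sin\varphi,\qquad(r^{(d-1)/2}u)'=k\varrho\cos\varphi, \]
and continue $\varphi$ and $\varrho$ to $r>1$ by solving
\[ \varphi'=k+\frac K{kr}s(\varphi)\sin^2\varphi,\qquad
(\log\varrho^2)'=-\frac K{kr}s(\varphi)\sin2\varphi . \]
Then $(H-k^2)u=0$, where $V=-Ks(\varphi(r))/r-c_d/r^2$ for $r>1$. This potential
satisfies \eqref{K}. Since $\varphi'=k+O(1/r)$, integration by parts gives
$\log\varrho^2=-(K\mu/k)\log r+O(1)$. Hence $u\in L^2$, and $k^2$ is an eigenvalue.

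The same construction shows why we have to average over the energy. Take any $k>0$ and
any $s$ with $\mu>0$, and replace $K/r$ by $1/(r\log(2+r))$. Then $V=o(1/r)$ and
$\varrho\to0$, so that $R^{-1}\|u\|_{B_R}^2\to0$. By \cite[Theorem 1.1 and Remark 3]{KL},
the spectral measure of any compactly supported $f$ with $\int fu\,dx\ne0$ then has an
infinite upper derivative at $k^2$. Thus the spectral densities given by Theorem
\ref{main} need not be locally bounded, and the limiting absorption principle in its
usual locally uniform form fails.

Two questions are left open when $K>0$. Our argument does not describe the spectrum in
$(0,E_*]$. In particular, it does not decide whether Kiselev's theorem \cite{Ki} on the
absence of singular continuous spectrum at these energies extends to $d\ge2$. Also, we
have proved the growth bound \eqref{lin} only for $K=0$.

\section*{Appendix. Long range potentials}

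\begin{theoremA}
Let $V=V_1+V_2$, where both terms are real and bounded and $V_1$ satisfies \eqref{K}.
Suppose that $V_2\in C^1$ and $|V_2|+|x\cdot\nabla V_2|\le C\jx^{-\nu}$ for some $\nu>0$.
Then $H$ has no singular continuous spectrum in $(E_*,\infty)$. Its eigenvalues there, if
any, have finite multiplicity and do not accumulate inside this interval.
\end{theoremA}

\begin{proof}
We may assume that $\nu\le1/2$. The commutator form is now
\[ \m(w)=\|\nabla w\|^2+\Re\int V_1\bar w\,Dw-\frac12\int(x\cdot\nabla V_2)|w|^2 . \]
Identity \eqref{vir} and Lemma \ref{seq} hold with the same proofs. By \eqref{vir}, $\m$
vanishes on eigenfunctions. So Lemma \ref{seq} excludes an orthonormal sequence of
eigenfunctions whose eigenvalues converge to a point above $E_*$. Corollary \ref{mourre}
holds on compact intervals free of eigenvalues.

Section 3 applies when $k^2$ is not an eigenvalue, with two changes. First, in the proof
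of \eqref{ext} the terms containing $V$ are now $O(t^{1-\nu})$. Thus \eqref{ext} holds
with the exponent $\nu$ in place of $1/2$, and we put
$\cR=\eps^{1/4}+\eps^{-N}(R/t)^{\nu/2}$. Second, in $\cE_1$ we replace
$Q_\eps V|u|^2$ by $Q_\eps V_1|u|^2$, which changes $\cE_1$ by $O(\cR)$. The contribution
of $V_2$ to $-\sigma t\cE_1'$ is then
\[ \int vP_\eps'V_2|u|^2-\sigma t\int\partial_r\big(Q_\eps(y)V_2\big)|u|^2
=O(\eps^{-N}t^{-\nu}). \]
So \eqref{id} holds with $V_1$ in place of $V$ and with an error $O(\cR)$. The rest of
Section 3 is unchanged, with $a<\nu/2$. Theorem \ref{rad} and Lemma \ref{borel} follow as
before on compact intervals free of eigenvalues, and the spectrum in the interior of such
an interval is purely absolutely continuous.
\end{proof}

\end{document}
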